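# The Lions–Perthame–Tadmor conjecture for scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lions, Perthame and Tadmor conjectured in 1994 that bounded entropy solutions of a scalar conservation law with an $\alpha$-nondegenerate flux belong to $W^{s,1}_{\rm loc}$ for every $s<\alpha$. We prove this for every smooth flux in every dimension, through a stronger oscillation estimate. We also locate the smoothness threshold: the conjecture holds when $F'\in C^\nu$ with $\nu>1/\alpha$, and can fail when $\nu<1/\alpha$.

## 1. Introduction

Consider Kružkov entropy solutions, with values in a compact interval $I$, of
$$\partial_tu+\operatorname{div}_xF(u)=0,\qquad x\in\mathbb R^d. \tag{1.1}$$
Put $a=F'$. The flux is *$\alpha$-nondegenerate*, where $0<\alpha\le1$, if
$$|\{v\in I:\ |\zeta\cdot(1,a(v))|<\eta\}|\le K\eta^\alpha\qquad\text{for all unit }\zeta\in\mathbb R^{1+d},\ \eta>0. \tag{1.2}$$
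The conjecture of [LPT] is that then $u(t,\cdot)\in W^{s,1}_{\rm loc}$ for all $t>0$ and $s<\alpha$. The main example is the multidimensional Burgers equation, $a(v)=(v,\dots,v^d)$, for which $\alpha=1/d$.

### Previous results

Velocity averaging gives $s<\alpha/(2+\alpha)$ [LPT]. Tadmor and Tao [TT] reach $s<\alpha/(1+2\alpha)$ under an additional hypothesis, and Gess and Lamy [GL] give refinements for isolated degeneracies. For $\alpha=1/d$ these two exponents are $1/(2d+1)$ and $1/(d+2)$.

For $d=1$, the conjectured exponent is known for convex fluxes and under restrictions on the zeros of $F''$ [BGJ, Ch, Ja, Ma]. Oscillating solutions show that one cannot exceed $\alpha$ [DW, Ju, GGJJ]. Cheverry, Harb and Junca [CHJ] recently studied such oscillations near nonconstant states.

For $d\ge2$ the conjecture has remained open, even for the Burgers flux. A proof announced in [GJ] is marked as incomplete by its authors.

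### New results

Say that the flux has *type $N$* if $a\in C^N(I)$ and $a'(v),\dots,a^{(N)}(v)$ span $\mathbb R^d$ for every $v\in I$. Throughout, $B=(-1,1)^n$ in the relevant dimension $n$, and osc denotes essential oscillation.

**Theorem 1.** Let the flux have type $N$, and let $0<\theta<1$. Every entropy solution $u:B\subset\mathbb R^{1+d}\to I$ of (1.1) satisfies
$$\int_{\frac12B}\Big(\operatorname*{osc}_{z+hB}u\Big)^N dz\le C h^\theta,\qquad 0<h\le\tfrac14, \tag{1.3}$$
where $C$ does not depend on $u$ or $h$.

**Corollary 2 (the conjecture).** Assume (1.2). Suppose that $a\in C^\nu(I)$ for some real $\nu>1/\alpha$, or that $1/\alpha$ is an integer and $a\in C^{1/\alpha}(I)$. Then every entropy solution with initial values in $I$ satisfies, for all $s<\alpha$,
$$u\in W^{s,1/\alpha}_{\rm loc}((0,\infty)\times\mathbb R^d),\qquad u(t,\cdot)\in W^{s,1}_{\rm loc}(\mathbb R^d)\ \text{ for every }t>0.$$
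The bounds are independent of the initial data.

**Corollary 3.** Let the flux have type $N$, and let $0<s<1/N$.

1. Solutions that are periodic with respect to a given lattice converge to their mean $\bar u$, with $\|u(t)-\bar u\|_{L^\infty}\le Ct^{-s}$.
2. Outside a space-time set of Hausdorff dimension at most $d+Ns$, one has $\operatorname{osc}_{z+hB}u=O(h^s)$ as $h\to0$.

**Theorem 4 (smoothness is needed).** Let $0<\alpha<1$ and $1\le\nu<1/\alpha$, and let $s$ lie in the nonempty interval
$$\frac{\nu\alpha}{\nu+1-\nu\alpha}<s<\alpha .$$
For $d=1$ there are a flux satisfying (1.2) with $a\in C^\nu$, and an entropy solution with values in $I$, such that $u(t,\cdot)\notin W^{s,1}_{\rm loc}$ for every $t>0$.

A single shock rules out $\theta>1$ in (1.3). If $N$ is the minimal type, there are planar waves of amplitude $\delta$ and wavelength comparable to $\delta^N$ that stay smooth for unit time. So the power $N$ cannot be lowered. For the Burgers flux on $\mathbb T^d$, such waves also show that the uniform decay exponent cannot exceed $1/d$. We do not treat the endpoint $\theta=1$, or the borderline case in which $\nu=1/\alpha$ is not an integer.

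### Idea of the proof

The dissipation in the $L^1$ contraction between $u$ and a translate of $u$ is bounded by the $L^1$ modulus of continuity of $u$. Hence any regularity already known limits the number of rescalings of $u$ in which this dissipation is significant.

We call a solution *rigid* if this dissipation vanishes for all translations in one distinguished direction. A rigid solution can be rearranged into an ordered family of entropy solutions that have bounded variation in that direction. At small amplitudes these behave like solutions in one dimension less. Induction on the dimension then turns a loss $\gamma$ in the regularity estimate into the smaller loss $\gamma/(N+\gamma)$.

Anisotropic rescaling was used for conservation laws by Silvestre [Si]. Our induction on scales is modelled on decoupling for the moment curve [BDG]. Lemma 10 draws on Perthame's uniqueness argument [Pe] and Brenier's level-set formulation [Br].

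## 2. Preliminaries

We write the equation as $\operatorname{div}_zA(u)=0$ with $z\in\mathbb R^n$, and call $b=A'$ its *curve*. A *solution* is a bounded weak solution such that, for every $v$,
$$m_v:=-\operatorname{div}\big[1_{u>v}(A(u)-A(v))\big]=-\operatorname{div}\big[1_{u<v}(A(v)-A(u))\big]\ge0. \tag{2.1}$$
This is the entropy condition. Put $m=\int m_v\,dv$. A superscript indicates the solution when needed. Differentiating (2.1) gives the kinetic equation
$$b(v)\cdot\nabla1_{u>v}=\partial_vm_v .$$
For any two solutions, Kružkov's inequality [Kr] states that
$$\mu[u,w]:=-\operatorname{div}\big[\operatorname{sgn}(u-w)(A(u)-A(w))\big]\ge0. \tag{2.2}$$
If $\omega=-\operatorname{div}q\ge0$ in $B$, testing with cutoffs gives
$$\omega(B)\le C\|q\|_{L^\infty(B)},\qquad \omega(\tfrac12B)\le C\|q\|_{L^1(B)}. \tag{2.3}$$

Consider a family of curves bounded in $C^1(I)$ that satisfy $|\{v\in I:|\zeta\cdot b(v)|<\eta\}|\le K\eta^\alpha$ for unit $\zeta$, with common $K$ and $\alpha$. We use two published results about solutions $u:B\to I$. Their constants depend only on $n,I,K,\alpha$ and the $C^1$ bound.

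**(F1) Compactness** ([LPT]; see [Si, §5] for the local form). These solutions are bounded in $W^{s,1}_{\rm loc}(B)$ for some $s>0$. Hence they are precompact in $L^1(B)$.

**(F2) Local maximum principle** [Si]. For some $c>0$ and all $v\in I$,
$$\|(u-v)_\pm\|_{L^\infty(\frac12B)}\le C\|(u-v)_\pm\|_{L^1(B)}^{c}.$$

If $|g^{(j)}|\ge c$ on an interval and $j\ge1$, then $|\{|g|<\eta\}|\le C\eta^{1/j}$ there. Consequently a flux of type $N$ satisfies (1.2) with $\alpha=1/N$ [Si, §2.3].

If $m=0$, the one-sided $v$-derivatives of (2.1) show that $1_{u>v}$ and $1_{u<v}$ are invariant along $b(v)$ for every $v$. This gives a propagation property.

**(P)** Let $m=0$ and $v_1>\dots>v_n$. If $\{u>v_1\}$ has density one at $z$, then $\{u>v_n\}$ has density one at $z+t_1b(v_1)+\dots+t_nb(v_n)$, provided the polygonal path stays in the domain. The same holds for the sets $\{u<v\}$ with increasing levels.

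Write $D(z)=1-|z|_\infty$. With the convention $\sup\emptyset=0$, set
$$\rho_\kappa(z)=\sup\{0<\rho\le D(z):\ \operatorname{osc}_{z+\rho B}u\le\kappa\}.$$

**Lemma 5.** Uniformly for a family as above, $|\{z\in B:\rho_\kappa(z)<\tau\}|\le C_\kappa\tau$.

*Proof.* We claim that there is $\eta\in(0,1)$ such that $m(B)\le\eta$ implies $\operatorname{osc}_{\eta B}u\le\kappa$.

Otherwise, take counterexamples $u_k$ with $\eta_k\to0$. Along a subsequence, the curves converge uniformly to a nondegenerate curve $b$, and $u_k$ converges in $L^1$ to a solution $u$ with $m=0$.

Partition $I$ into intervals of length at most $\kappa/4$. In each of them choose $v_1>\dots>v_n$ with $b(v_1),\dots,b(v_n)$ independent. By (P), on a small cube about $0$, either $u\le v_1$ a.e. or $u>v_n$ a.e. Hence $\operatorname{osc}u\le\kappa/2$ near $0$. By (F2), $\operatorname{osc}u_k\le\kappa$ on a fixed smaller cube for large $k$. This contradiction proves the claim.

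By scaling, if $D(z)\ge\rho$ and $\rho_\kappa(z)<\eta\rho$, then $m(z+\rho B)>\eta\rho^{n-1}$. Since $m(B)\le C$ by (2.3), Fubini's theorem shows that such points $z$ have measure at most $C\rho/\eta$. Finally, $|\{D<\rho\}|\le C\rho$. ∎

## 3. Flat boxes and induction on scales

Now let $n=N+1$ and $z=(z_0,\dots,z_N)$. The *model curve* is
$$b_*(v)=(1,v,v^2/2,\dots,v^N/N!).$$
A curve $b\in C^N(\mathbb R;\mathbb R^{N+1})$ is *good* if $\|b-b_*\|_{C^N[-2,2]}\le\varepsilon_0$, for a small fixed $\varepsilon_0(N)$. By the sublevel estimate above, Section 2 applies uniformly to good curves with $I=[-1,1]$.

For $0<\delta\le1$ define the matrix and the rescaled curve
$$E_{v,\delta}=\big(b(v),\ \delta b'(v),\ \dots,\ \delta^Nb^{(N)}(v)\big),\qquad b_{v,\delta}(w)=E_{v,\delta}^{-1}\,b(v+\delta w).$$
For good $b$ and $|v|,|v'|\le2$, Taylor's formula gives, with some $\Lambda=\Lambda(N)\ge1$,
$$c\delta^NB\subset E_{v,\delta}B\subset8B,\qquad E_{v',\delta}B\subset\Lambda E_{v,\delta}B\quad\text{if }|v-v'|\le5\delta. \tag{3.1}$$
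It also shows that, for fixed $b$, we have $b_{v,\delta}\to b_*$ in $C^N[-2,2]$ as $\delta\to0$, uniformly in $|v|\le2$. Directly from the definitions,
$$E^{\,b}_{v,\delta}\,E^{\,b_{v,\delta}}_{w,\kappa}=E^{\,b}_{v+\delta w,\,\delta\kappa}. \tag{3.2}$$
For the model curve, $b_{v,\delta}=b_*$. In that case $E_{v,\delta}$ is lower triangular with diagonal $(1,\delta,\dots,\delta^N)$, and in particular $E_{v,\delta}e_N=\delta^Ne_N$.

A *normalized solution* is a solution on $B$ with $|u|\le1$ and a good curve. It is a *model solution* if its curve is $b_*$.

For given $\delta$, write
$$Q(z,v,T)=z+TE_{v,\delta}B .$$
This box is *flat* for $u$ if $|v|\le2$, $0<T\le D(z)/16$, and $|u-v|\le\delta$ a.e. on it. For $0<\theta<1$ define
$$r_\delta(z)=\sup\{T:\ Q(z,v,T)\text{ is flat for some }v\},\qquad M_u^\theta(\delta)=\int_B r_\delta^{-\theta}\,dz .$$
The function $r_\delta$ is lower semicontinuous. By (3.1),
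$$Q(z,v,T)\text{ flat}\quad\Longrightarrow\quad r_\delta\ge T/2\ \text{ on }Q(z,v,T/2). \tag{3.3}$$
Also $r_\delta\ge\rho_\delta/16$. So Lemma 5 gives, for all normalized solutions,
$$M_u^\theta(\delta)\le C(\theta,\kappa)\qquad\text{for }\kappa\le\delta\le1. \tag{3.4}$$

A family of normalized solutions has *exponent $\gamma\ge0$* if, for all $\theta\in(0,1)$ and $\varepsilon>0$,
$$M_u^\theta(\delta)\le C_{\theta,\varepsilon}\,\delta^{-\gamma-\varepsilon}\qquad(0<\delta\le1)$$
uniformly in the family. Our goal is exponent $0$.

**Lemma 6.** A family with exponent $\gamma$ satisfies $\int_{\frac12B}(\operatorname{osc}_{z+hB}u)^{N+\gamma}dz\le C_\theta h^\theta$ for all $\theta\in(0,1)$ and $h\le1/4$.

*Proof.* By (3.1), an oscillation larger than $2\delta$ on $z+hB$ forces $r_\delta(z)\le Ch\delta^{-N}$. This happens on a set of measure at most $Ch^\theta\delta^{-N\theta-\gamma-\varepsilon}$. Integrate against $\delta^{N+\gamma-1}d\delta$, with $\varepsilon<N(1-\theta)$. ∎

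**Lemma 7 (Whitney covering).** The set $\{r_\delta>0\}$, which has full measure, is covered by countably many flat boxes $Q_i=Q(z_i,v_i,T_i)$ with dyadic $T_i$. Their overlap is at most $C$, and $T_i\le r_\delta\le CT_i$ on $Q_i$. Here $C=C(N)$.

*Proof.* For each $z$ in the set, choose a flat box $Q(z,v_z,R_z)$ with $R_z>r_\delta(z)/2$. Choose a dyadic $T_z\in(R_z/4\Lambda,\,R_z/2\Lambda]$, and put $Q_z=Q(z,v_z,T_z)$.

By (3.3), $r_\delta\ge R_z/2$ on $Q_z$. We also have $r_\delta\le4R_z$ there. Indeed, suppose that $y\in Q_z$ and that $Q(y,v',T')$ is flat with $T'>4R_z$. Then $|v'-v_z|\le2\delta$, so $z\in Q(y,v',T'/2)$ by (3.1). Now (3.3) gives $r_\delta(z)>2R_z$, a contradiction.

Thus, if $Q_z$ meets $Q_y$, then $T_z\le16T_y$ and $|v_z-v_y|\le2\delta$. Take a maximal disjoint family among the boxes $Q(z,v_z,T_z/20\Lambda)$. By (3.1), the corresponding boxes $Q_z$ cover the set. Comparing volumes bounds their overlap. ∎

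Each Whitney box defines a solution on $B$ with curve $b_{v_i,\delta}$, and a weight:
$$u_i(y)=\frac{u(z_i+T_iE_{v_i,\delta}\,y)-v_i}{\delta},\qquad w_i=T_i^{-\theta}\,\frac{|Q_i|}{|B|}.$$
Suppose that the rescaled curves are good, as they always are in the model case. By (3.2), a flat box for $u_i$ of size $T$ and amplitude $\kappa$ maps to a flat box for $u$ of size $T_iT$ and amplitude $\delta\kappa$. The boundary restriction holds because $T_i\le r_\delta\le D/16$ on $Q_i$. Therefore
$$M_u^\theta(\kappa\delta)\le\sum_iw_iM_{u_i}^\theta(\kappa),\qquad\sum_iw_i\le C_0M_u^\theta(\delta), \tag{3.5}$$
with $C_0=C_0(N)$.

For a model solution, put $V(u)=|\partial_{z_N}u|(B)$. Let $\mu_s^u=\mu[u,u(\cdot+se_N)]$ on $B\cap(B-se_N)$, extended by zero. Changing variables gives
$$\begin{aligned}
w_i\,m^{u_i}(B)&=T_i^{1-\theta}\delta^{-2}\,m^u(Q_i),\\
w_i\,V(u_i)&=T_i^{1-\theta}\delta^{N-1}\,|\partial_{z_N}u|(Q_i),\\
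w_i\,\mu_s^{u_i}(B)&\le T_i^{1-\theta}\delta^{-1}\,\mu^u_{sT_i\delta^N}(Q_i).
\end{aligned} \tag{3.6}$$
We have $m^{u_i}(B)\le C$, and the boxes meeting $\{r_\delta>\tau\}$ have $T_i\ge c\tau$. So the first line of (3.6) yields
$$m^u(\{r_\delta>\tau\})\le C\delta^2\tau^{\theta-1}M_u^\theta(\delta). \tag{3.7}$$

The next lemma passes estimates from a special class of solutions to a larger one. We will use it four times.

**Lemma 8.** Let $\mathcal Z$ be a family of model solutions with exponent $0$. Let $J$ be a $[0,\infty]$-valued functional on a class of normalized solutions that contains all model solutions. Assume that, whenever $J(u_k)\to0$, the curves of $u_k$ tend to $b_*$ in $C^N[-2,2]$ and every $L^1$ limit point of $(u_k)$ lies in $\mathcal Z$. Fix $\theta\in(0,1)$ and $\varepsilon>0$.

(a) There are $\kappa,\eta\in(0,1)$ such that $J(u)\le\eta$ implies $C_0M_u^\theta(\kappa)\le\kappa^{-\varepsilon}$.

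(b) If a model solution $u$ satisfies $\sum_iw_iJ(u_i)\le H\delta^{-\gamma}$ for every $\delta$, with $\gamma\ge0$, then $M_u^\theta(\delta)\le C(1+H)\delta^{-\gamma-\varepsilon}$. The constant $C$ is independent of $u$ and $H$.

*Proof.* (a) Since $\mathcal Z$ has exponent $0$, we can fix $\kappa$ with
$$2^{N+1}C_0\sup_{u\in\mathcal Z}M_u^\theta(\kappa/2)<\kappa^{-\varepsilon}.$$
If no $\eta$ works, (F1) gives counterexamples $u_k$ converging in $L^1$ to some $u\in\mathcal Z$.

Let $z+TE_{v,\kappa/2}B$ be flat for $u$ at amplitude $\kappa/2$. By (F2), for large $k$ we have $|u_k-v|\le\kappa$ on $z+\frac34TE_{v,\kappa/2}B$. For large $k$, this set contains the box of size $2^{-N-1}T$ and amplitude $\kappa$ for the curve of $u_k$. Hence
$$\liminf_k r_\kappa^{u_k}\ge2^{-N-1}r^u_{\kappa/2}\quad\text{pointwise}.$$
The functions $(r_\kappa^{u_k})^{-\theta}$ are uniformly integrable, by (3.4) with a larger $\theta$. So $\limsup_k M^\theta_{u_k}(\kappa)\le2^{N+1}M_u^\theta(\kappa/2)$, a contradiction.

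(b) In (3.5), use (a) when $J(u_i)\le\eta$. Otherwise, (3.4) gives $M_{u_i}^\theta(\kappa)\le CJ(u_i)$. Thus
$$M_u^\theta(\kappa\delta)\le\kappa^{-\varepsilon}M_u^\theta(\delta)+CH\delta^{-\gamma}.$$
Iterate, starting from (3.4). ∎

## 4. The model equation

**Theorem 9.** For every $N\ge0$, the family of all model solutions has exponent $0$.

For $N=0$, solutions are constant and $r_\delta=D/16$. We now fix $N\ge1$ and assume the theorem for $N-1$.

### 4.1. Bounded variation in the last variable

Suppose that a model solution does not depend on $z_N$, say $u(z)=w(z')$. Then $w$ is a model solution of order $N-1$. Since $E_{v,\delta}$ is lower triangular,
$$r^u_\delta(z)\ge\min\{r_\delta^w(z'),\,D(z)/16\}.$$
By induction, these solutions form a family $\mathcal Z$ with exponent $0$.

Apply Lemma 8 with $J=V$. By (3.6) and $N\ge1$, we have $\sum_i w_iV(u_i)\le CV(u)$. So every model solution satisfies
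$$M_u^\theta(\delta)\le C_{\theta,\varepsilon}\,(1+V(u))\,\delta^{-\varepsilon}. \tag{4.1}$$

### 4.2. Rearranging a rigid solution

Call a solution with curve $b_*$ *rigid* if, for every $s$, the measure $\mu[u,u(\cdot+se_N)]$ vanishes on the common domain.

Throughout this subsection, $u$ is rigid on $3B$ and $|u|\le1$. For $z\in B$ and $s,\lambda\in(0,1)$, set
$$u^s(z)=u(z+se_N),\qquad f(z,v)=\int_0^1 1_{u^s(z)>v}\,ds,\qquad U^\lambda(z)=\sup\{v:f(z,v)>\lambda\}.$$
The function $f$ is nonincreasing and right continuous in $v$. Hence $U^\lambda(z)>v$ exactly when $f(z,v)>\lambda$. The functions $U^\lambda$ are pointwise ordered, and for every bounded Borel function $g$,
$$\int_0^1g(U^\lambda(z))\,d\lambda=\int_0^1g(u^s(z))\,ds. \tag{4.2}$$

**Lemma 10.** Each $U^\lambda$ is a model solution. Moreover,
$$\int_0^1m_v^{U^\lambda}d\lambda=\int_0^1m_v^{u^s}ds,\qquad\int_0^1M^\theta_{U^\lambda}(\delta)\,d\lambda\le C_{\theta,\varepsilon}\,\delta^{-\varepsilon}. \tag{4.3}$$

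*Proof.* We have $2f(1-f)=\iint|1_{u^s>v}-1_{u^{s'}>v}|\,ds\,ds'$. Rigidity therefore gives
$$\operatorname{div}\int b_*(v)f(1-f)\,dv=0. \tag{4.4}$$

Let $f_j$ and $m_j$ be mollifications in $z$ of $f$ and $\int m_v^{u^s}ds$, at scale $1/j$. Then $b_*\cdot\nabla f_j=\partial_vm_j$. The function $m_j$ is nonnegative, Lipschitz in $v$, and zero for $|v|\ge1$. Put
$$R_j(z)=\int m_j(z,v)\,|d_vf_j(z,v)|.$$
Since $f_j$ is nonincreasing in $v$, integration by parts gives
$$\operatorname{div}\int b_*f_j(1-f_j)\,dv=\int(1-2f_j)\,\partial_vm_j\,dv=-2R_j .$$
By (4.4), the left side tends to zero in distributions. As $R_j\ge0$, it follows that $R_j\to0$ in $L^1_{\rm loc}$.

Let $\Phi\in C^2[0,1]$ be nondecreasing, with $\Phi(0)=0$. For every $k\in\mathbb R$, another integration by parts gives
$$\Big|\operatorname{div}\int_k^\infty b_*\Phi(f_j)\,dv+\Phi'(f_j(z,k))\,m_j(z,k)\Big|\le\|\Phi''\|_\infty R_j .$$
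Hence $\operatorname{div}\int_k^\infty b_*\Phi(f)\,dv\le0$, with equality for $k\le-1$. Let $\Phi$ tend boundedly and pointwise to $1_{(\lambda,1]}$. We obtain
$$\operatorname{div}\big[1_{U^\lambda>k}(A(U^\lambda)-A(k))\big]\le0,$$
with equality for $k\le-1$. So $U^\lambda$ is a solution. The identity in (4.3) follows from (2.1) and (4.2).

Finally,
$$\int_0^1|U^\lambda(z+he_N)-U^\lambda(z)|\,d\lambda=\int_{-1}^1|f(z+he_N,v)-f(z,v)|\,dv\le2|h|.$$
Fatou's lemma gives $\int_0^1 V(U^\lambda)\,d\lambda\le C$. Now apply (4.1). ∎

We next transfer this information back to $u$. This is where the ordering of the $U^\lambda$ is used.

**Lemma 11.** Let $0<\tau\le1/64$. Let $G$ be the open set of points $y\in\frac14B$ for which $|u-v'|\le\delta$ a.e. on some box $Q(y,v',T)\subset3B$ with $T>3\Lambda\tau$. Then
$$m^u(G)\le C_{\theta,\varepsilon}\,\delta^{2-\varepsilon}\tau^{\theta-1}.$$

*Proof.* For $(z,v)\in\frac34B\times[-1,1]$, write $Q=Q(z,v,\tau)$ and $2Q=Q(z,v,2\tau)\subset B$. The volume $|Q|$ does not depend on $(z,v)$. For $0<s<1/4$, put $G^s=G-se_N\subset\frac12B$. By Fubini's theorem,
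$$\tfrac14m^u(G)=\frac1{|Q|}\iint X(z,v)\,dz\,dv,\qquad X(z,v):=\int_0^{1/4}m_v^{u^s}(G^s\cap Q)\,ds. \tag{4.5}$$

We need a one-sided estimate. If a model solution $w$ satisfies $w\ge v-4\delta$ a.e. on $2Q$, or $w\le v+4\delta$ a.e. on $2Q$, then
$$m_v^w(Q)\le C\,\frac\delta\tau\,\big|\{y\in2Q:\ |w(y)-v|\le4\delta\}\big|. \tag{4.6}$$
Indeed, one of the two vector fields in (2.1) vanishes on $2Q$ outside the set on the right. On that set, $|E_{v,\delta}^{-1}(A(w)-A(v))|\le C\delta$. Testing with a cutoff adapted to $2Q$ gives (4.6).

Let $r^\lambda$ denote the function $r_\delta$ of $U^\lambda$, and let $S^\lambda=\{y\in2Q:|U^\lambda(y)-v|\le4\delta\}$. We claim that, for every $(z,v)$,
$$X(z,v)\le\int_0^1\Big[m_v^{U^\lambda}\big(Q\cap\{r^\lambda>\tau\}\big)+C\frac\delta\tau\,\big|S^\lambda\cap\{r^\lambda\le6\Lambda\tau\}\big|\Big]d\lambda. \tag{4.7}$$

*Case 1: for some $\lambda_0$, we have $|U^{\lambda_0}-v|\le4\delta$ a.e. on $2Q$.* By the ordering, (4.6) then applies to every $U^\lambda$. By (4.3), $X\le\int_0^1 m_v^{U^\lambda}(Q)\,d\lambda$.

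Fix $\lambda$. If $r^\lambda\le6\Lambda\tau$ a.e. on $S^\lambda$, then (4.6) bounds $m_v^{U^\lambda}(Q)$ by the second term in (4.7).

Otherwise, some Lebesgue point $y\in S^\lambda$ of $U^\lambda$ is the centre of a flat box $Q(y,v',6\Lambda\tau)$. Then $|v-v'|\le5\delta$, so
$$Q\subset Q(y,v,3\tau)\subset Q(y,v',3\Lambda\tau).$$
By (3.3), $r^\lambda>\tau$ on all of $Q$. So $m_v^{U^\lambda}(Q)$ equals the first term in (4.7).

*Case 2: there is no such $\lambda_0$.* Suppose that $m_v^{u^s}(G^s\cap Q)>0$. Choose $y\in G^s\cap Q$ in the support of $m_v^{u^s}$. By the definition of $G$, we have $|u^s-v'|\le\delta$ on a box $Q(y,v',3\Lambda\tau)$.

Necessarily $|v-v'|\le\delta$, since otherwise $m_v^{u^s}$ would vanish near $y$. So this box contains $2Q$, and $|u^s-v|\le2\delta$ on all of $2Q$. By (4.6) and (4.2),
$$X\le C\frac\delta\tau\int_0^1\big|2Q\cap\{|u^s-v|\le2\delta\}\big|\,ds=C\frac\delta\tau\int_0^1\big|2Q\cap\{|U^\lambda-v|\le2\delta\}\big|\,d\lambda .$$

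Let $y\in2Q$ be a Lebesgue point of $U^\lambda$ with $|U^\lambda(y)-v|\le2\delta$. If $r^\lambda(y)>6\Lambda\tau$, there is a flat box $Q(y,v',6\Lambda\tau)$ with $|v-v'|\le3\delta$. This box contains $2Q$, so $|U^\lambda-v|\le4\delta$ on $2Q$, which is excluded in Case 2. Thus $r^\lambda(y)\le6\Lambda\tau$, and (4.7) follows.

Now insert (4.7) in (4.5) and integrate in $(z,v)$. The condition $|U^\lambda(y)-v|\le4\delta$ confines $v$ to an interval of length $8\delta$. Hence
$$m^u(G)\le C\int_0^1\Big[m^{U^\lambda}(\{r^\lambda>\tau\})+\frac{\delta^2}\tau\,|\{r^\lambda\le6\Lambda\tau\}|\Big]d\lambda .$$
By (3.7) and Chebyshev's inequality, the integrand is at most $C\delta^2\tau^{\theta-1}M_{U^\lambda}^\theta(\delta)$. We conclude with (4.3). ∎

### 4.3. Rigid model solutions have exponent 0

For dyadic $\rho\le1/2$, the layer $L_\rho=\{\rho<D\le2\rho\}$ is covered by $C\rho^{-N}$ cubes $z+\frac\rho{12}B$ with $z+\rho B\subset B$. Under dilation by $\rho$, the measures $m$ and $\mu$ scale by $\rho^N$.

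Let $u$ be a rigid model solution. The set $\{r_\delta>\tau\}$ meets $L_\rho$ only if $\rho>8\tau$. For each covering cube of such a layer, apply Lemma 11 to $y\mapsto u(z+\rho y/3)$, with $\tau/(8\Lambda\rho)$ in place of $\tau$. Summing gives, for all $\theta'\in(0,1)$ and $\varepsilon>0$,
$$m^u(\{r_\delta>\tau\})\le C\delta^{2-\varepsilon}\sum_\rho(\tau/\rho)^{\theta'-1}\le C\delta^{2-\varepsilon}\tau^{\theta'-1}. \tag{4.8}$$

The model solutions with $m=0$ have exponent $0$. To see this, let $z$ be a Lebesgue point of such a solution, with value $v$. Apply (P) with the levels $v\mp j\delta/n$, for $1\le j\le n$. We have $b_*(v\mp j\delta/n)=E_{v,\delta}\,b_*(\mp j/n)$, and for each sign the vectors $b_*(\mp j/n)$ form a basis. So $Q(z,v,cD(z))$ is flat, with $c=c(N)$.

Apply Lemma 8 to this family, with $J(u)=m^u(B)$. For rigid $u$ and $\theta<\theta'<1$, (3.6) and (4.8) give
$$\sum_iw_iJ(u_i)\le C\delta^{-2}\sum_{T\le1\text{ dyadic}}T^{1-\theta}\,m^u(\{r_\delta>T/2\})\le C\delta^{-\varepsilon}.$$
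Hence $M_u^\theta(\delta)\le C\delta^{-2\varepsilon}$. So the rigid model solutions have exponent $0$.

### 4.4. Proof of Theorem 9

Suppose that, for some $\sigma\in[0,1/N]$, all model solutions satisfy
$$\int_{\frac12B}|u(z+he_N)-u(z)|\,dz\le C|h|^\sigma\qquad(|h|\le\tfrac14). \tag{4.9}$$
We show that they then have exponent $1-N\sigma$.

Put $J(u)=\int_{-2}^2\mu_s^u(B)\,ds$. Suppose that $J(u_k)\to0$ and $u_k\to u$ in $L^1$. Fatou's lemma gives $\mu_s^u=0$ for a.e. $s$, and continuity of translations extends this to all $s$. So Lemma 8 applies, with $\mathcal Z$ the family of rigid model solutions.

By (2.2), (2.3) and (4.9), every model solution satisfies $\mu_h^u(\frac14B)\le C|h|^\sigma$. Rescaling this to the cubes that cover $L_\rho$ gives
$$\mu_h^u(L_\rho)\le C(|h|/\rho)^\sigma\qquad(|h|\le\rho/4).$$
The Whitney boxes with $T_i=T$ lie in the layers with $\rho\ge8T$. So, for $|s|\le2$,
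$$\sum_{i:\,T_i=T}\mu^u_{sT\delta^N}(Q_i)\le C\delta^{N\sigma}\log(1/T).$$
By (3.6),
$$\sum_iw_iJ(u_i)\le C\delta^{N\sigma-1}\sum_{T\le1\text{ dyadic}}T^{1-\theta}\log(1/T)\le C\delta^{N\sigma-1}.$$
Lemma 8 now gives exponent $1-N\sigma$.

Estimate (4.9) is trivial for $\sigma=0$. So model solutions have exponent $\gamma_0=1$. If they have exponent $\gamma_k$, then Lemma 6 and Hölder's inequality give (4.9) for every $\sigma<1/(N+\gamma_k)$. They therefore have exponent
$$\gamma_{k+1}=1-\frac N{N+\gamma_k}=\frac{\gamma_k}{N+\gamma_k}.$$
Since $1/\gamma_{k+1}\ge1+1/\gamma_k$, we have $\gamma_k\to0$. ∎

## 5. General fluxes

### Proof of Theorem 1

*Step 1: a fixed good curve $b$.* Apply Lemma 8(a) with $\mathcal Z$ the family of all model solutions, and with $J$ the $C^N[-2,2]$ distance of the curve to $b_*$. For $\delta$ below some $\delta_1$, all the curves $b_{v,\delta}$ are good and lie within $\eta$ of $b_*$. So (3.5) gives
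$$M_u^\theta(\kappa\delta)\le\kappa^{-\varepsilon}M_u^\theta(\delta)\qquad(\delta\le\delta_1).$$
Together with (3.4), this shows that the normalized solutions with curve $b$ have exponent $0$. By Lemma 6, they satisfy (1.3) in $\mathbb R^{N+1}$.

*Step 2: small oscillation.* Let the flux have type $N$, and extend $a$ to a $C^N$ function on $\mathbb R$. Fix $v_0\in I$. The $N$-jets at $v_0$ of the $d+1$ components of $(1,a)$ are linearly independent. Append $N-d$ polynomials to obtain a curve $\tilde b$ in $\mathbb R^{N+1}$ whose matrix $E_{v_0,1}$ is invertible. By Taylor's formula, $\tilde b_{v_0,\delta_0}$ is good for some $\delta_0=\delta_0(v_0)>0$.

A solution of (1.1), extended to be independent of the $N-d$ new variables, is a solution with curve $\tilde b$. Suppose that $|u-v_0|\le\delta_0$. For a fixed small $T$ and all $z\in\frac12B$, the functions
$$y\mapsto\delta_0^{-1}\big(u(z+TE_{v_0,\delta_0}\,y)-v_0\big)$$
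are normalized solutions with curve $\tilde b_{v_0,\delta_0}$. Step 1 and a finite covering give (1.3) for small $h$. The remaining values of $h$ are trivial.

By compactness of $I$, there is therefore $\kappa>0$ such that (1.3) holds uniformly for all solutions with $\operatorname{osc}_Bu\le\kappa$.

*Step 3: arbitrary solutions.* Now let $n=d+1$. The function $\rho=\rho_\kappa$ is $1$-Lipschitz for the sup norm. If $\rho(y)\ge4h$, then Step 2, rescaled to $y+\rho(y)B$, gives
$$\rho(y)^{-n}\int_{y+\frac12\rho(y)B}\Big(\operatorname*{osc}_{z+hB}u\Big)^Ndz\le Ch^\theta\rho(y)^{-\theta}.$$
Integrate over all such $y$. By Lemma 5, the right side integrates to at most $Ch^\theta$.

On the left, each $z$ with $\rho(z)\ge8h$ receives a weight at least $c>0$ from the points $y$ with $|y-z|_\infty<\rho(z)/4$. The remaining set $\{\rho<8h\}$ has measure at most $Ch$, again by Lemma 5. This proves (1.3). ∎

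### Proof of Corollary 2

Let $N=\lfloor1/\alpha\rfloor$. Suppose that some $\xi\ne0$ were orthogonal to $a'(v_0),\dots,a^{(N)}(v_0)$. Taylor's formula would give $\xi\cdot(a(v)-a(v_0))=o(|v-v_0|^{1/\alpha})$, contradicting (1.2). So the flux has type $N$.

Since $u$ is bounded and $N\le1/\alpha$, Theorem 1 gives
$$\int_\Omega|u(z+y)-u(z)|^{1/\alpha}\,dz\le C|y|^\theta$$
for every compact $\Omega\subset(0,\infty)\times\mathbb R^d$, all small $y$, and all $\theta<1$. This implies the space-time assertion.

For a fixed time, let $L=\sup_I|a|$ and let $y\in\mathbb R^d$ be small. The local $L^1$ contraction gives
$$\int_{|x|<R}|u(t,x+y)-u(t,x)|\,dx\le\frac2t\int_{t/2}^t\int_{|x|<R+Lt}|u(t',x+y)-u(t',x)|\,dx\,dt'\le C|y|^{\theta\alpha}.$$
Hence $u(t,\cdot)\in W^{s,1}_{\rm loc}$ for all $s<\alpha$. ∎

### Proof of Corollary 3

(1) For large $R$, apply (1.3) to $u(R(1+t),Rx)$ with $h=C/R$. Choose $C$ so that each time slice of $z+hB$ contains a period cell. By the maximum principle, the oscillation on this cube is at least $\operatorname{osc}u(2R,\cdot)$. Hence $\operatorname{osc}u(2R,\cdot)\le CR^{-\theta/N}$.

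(2) Let $h=2^{-k}$. Call a dyadic cube of side $h$ in $\frac12B$ *bad* if it contains a point $z$ with $\operatorname{osc}_{z+hB}u>h^s$. By (1.3) at scale $2h$, there are at most $Ch^{\theta-Ns-d-1}$ bad cubes. So the points that lie in bad cubes for infinitely many $k$ form a set of dimension at most $d+1-\theta+Ns$. Let $\theta\to1$. ∎

## 6. Proof of Theorem 4

Fluxes with infinitely many inflection points were used for a different counterexample in [BM]. Here we make $a$ oscillate so quickly that its primitive is much smaller than (1.2) suggests.

Choose a noninteger $q\in(\nu,1/\alpha)$ and $\beta\in(q\alpha,1)$ such that
$$\beta<s(q+1-\beta). \tag{6.1}$$
This is possible by taking $q$ close to $\nu$ and $\beta$ close to $\nu\alpha$.

**The flux.** Let $\phi$ be odd, $1$-periodic and symmetric about $1/4$, and let it be smooth with $\phi'>0$ on $(0,1/4)$. Require that $\phi(w)=w^{1/\alpha}$ near $0^+$, and that $\phi(w)=1-|w-\frac14|^{1/\alpha}$ near $1/4$.

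Then $\phi\in C^q$, and its derivatives of order less than $q$ vanish at the integers. The primitive $\int_0^w\phi$ is nonnegative and vanishes at the integers. For all $c\in\mathbb R$ and $\eta>0$,
$$|\{w\in[0,1]:|\phi(w)-c|<\eta\}|\le C\eta^\alpha .$$

For $k\ge1$, put
$$\delta_k=2^{-k},\qquad\ell_k=\delta_k\lceil\delta_k^{\beta-1}\rceil\in[\delta_k^\beta,2\delta_k^\beta],\qquad v_k=\sum_{j\ge k}\ell_j .$$
Let $I=[0,v_1]$ and $I_k=[v_{k+1},v_k]$. Define
$$a(v)=\delta_k^q\,\phi\big((v-v_k)/\delta_k\big)\quad\text{on }I_k,$$
and $a=0$ elsewhere. The pieces have uniformly bounded $C^q$ norms and vanishing jets at their endpoints. So $a\in C^q\subset C^\nu$. Also
$$|\{v\in I:|a(v)-c|<\eta\}|\le C\eta^\alpha\sum_k\ell_k\delta_k^{-q\alpha}\le C\eta^\alpha .$$
Since $a$ is bounded, this implies (1.2). The flux $F(v)=\int_0^va$ satisfies
$$F\ge0,\qquad F(v_k)=0,\qquad F\le C\delta_k^{q+1}\ \text{ on }I_k. \tag{6.2}$$

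**The solution.** Let $X_k=(\frac1{k+1},\frac1k)$ and $h_k=k\,\delta_k^{q+1-\beta}$. On $X_k$, set $u_0=v_k$ where $\sin(\pi x/h_k)>0$, and $u_0=v_{k+1}$ elsewhere. Set $u_0=0$ for $x<0$ and $u_0=v_1$ for $x>1$.

Any bounded nondecreasing function $w(x)$ with $F(w)=0$ is a stationary entropy solution. Indeed, its Kružkov flux $-\operatorname{sgn}(w-c)F(c)$ is nonincreasing in $x$. Compare $u$ with the two such staircases that equal $v_{k+1}$, respectively $v_k$, on each $X_k$. This gives $u(t,x)\in I_k$ for all $t>0$ and a.e. $x\in X_k$.

For large $k$, choose an interval $Y_k$ with endpoints in $h_k\mathbb Z$, such that $|Y_k|\ge|X_k|/2$ and $Y_k\cup(Y_k+h_k)\subset X_k$. Put
$$P_k(t)=\int_{Y_k}\big(u(t,x)-u(t,x+h_k)\big)\sin(\pi x/h_k)\,dx .$$
Then $P_k(0)=\frac2\pi\ell_k|Y_k|$. The equation and (6.2) give
$$|P_k(t)-P_k(0)|\le Ct\,\delta_k^{q+1}h_k^{-1}|Y_k|=Ct\,k^{-1}\delta_k^\beta|Y_k| .$$
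So, for each fixed $t$ and all large $k$,
$$\|u(t,\cdot+h_k)-u(t,\cdot)\|_{L^1(0,1)}\ge c\,k^{-2}\delta_k^\beta .$$
By (6.1), the right side divided by $h_k^s$ tends to infinity. Hence $u(t,\cdot)\notin W^{s,1}_{\rm loc}$. ∎
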